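\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bphi}{\bm\phi}
\newcommand{\bpsi}{\bm\psi}
\newcommand{\bsig}{\bm\sigma}
\newcommand{\be}{\bm e}
\newcommand{\bd}{\bm d}
\newcommand{\bu}{\bm u}
\newcommand{\bv}{\bm v}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
\newcommand{\bX}{\bm X}
\newcommand{\bN}{\bm N}
\newcommand{\Lo}{\mathsf L_0}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\St}{\mathfrak S}
\newcommand{\lc}{\lambda_{\rm crit}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Rigorous derivation of the $3/2$ law and of scaling instability for axially compressed dented cylindrical shells}
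\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that small imperfections of shape change the exponent in the buckling law of an axially compressed circular cylindrical shell, as conjectured by Grabovsky and Harutyunyan. The shell is a three-dimensional hyperelastic body of thickness $h$, whose classical critical strain is of order $h$. For a nondegenerate ring dent of fixed, arbitrarily small amplitude $\delta$, the critical strain is $h^{3/2}$, up to a logarithmic factor, for almost every $\delta$. This exponent comes from Diophantine approximation, and it fails on a dense set of amplitudes. For imperfections without symmetry, in a shell held by elastic grips, we find the amplitude at which the classical law breaks down. The classical formula stays exact if $\delta\ll\sqrt h$, while every nonzero smooth localized imperfection of amplitude $h^\gamma$, $0<\gamma<1/2$, changes the exponent.
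\end{abstract}

\section{Introduction}
Classical shell theory predicts that a circular cylindrical shell of radius 1 and thickness $h$ buckles at the axial strain
\begin{equation}\label{classical}
\lambda^*(h)=\frac{h}{\sqrt{3(1-\nu^2)}}.
\end{equation}
Measured loads are much lower, and they scale roughly like $h^{3/2}$ \cite{zmc}. Grabovsky and Harutyunyan \cite{gh} derived (\ref{classical}) from three-dimensional hyperelasticity, using the theory in \cite{gt}. Thus the approximations of shell theory do not cause the discrepancy. In \cite{gh13,gh16} they proposed that the load exhibits \emph{scaling instability}: imperfections alter its exponent. They obtained the exponent $5/4$ for imperfections of load. They conjectured that imperfections of shape, such as small dents, create a hoop stress that lowers the critical strain to $h^{3/2}$, the order of the Korn constant of the perfect shell \cite{gh14}.

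The closest rigorous result is due to Harutyunyan and Rodrigues \cite{hr}. They place the critical load between $h^{8/5}$ and $h^{3/2}$ for straight cylinders whose cross-section has points of zero curvature. Such shells are not $C^2$-close to the circular one, and their pre-buckled state is homogeneous. Koiter's theory \cite{k45,k63} and its extension to ring dents \cite{htm} describe, within shell equations, how imperfections with amplitude of order $h$ reduce the coefficient in (\ref{classical}). Recent computations in that regime show an irregular dependence of the load on the size of a dent \cite{ys}.

We prove two theorems. The first concerns an axisymmetric dent $r=1+\delta g(z)$, independent of $h$, under the boundary conditions of \cite{gh}. For almost every amplitude $\delta$,
\[
\lc(h)=h^{3/2+o(1)}.
\]
This is the conjectured law, and it occurs for shells arbitrarily $C^\infty$-close to the circular cylinder. The exponent is not inherited from the perfect shell. A dent contains a zone of negative Gaussian curvature between two zones of positive curvature, and this zone traps bending waves. A wave with circumferential wave number $n$ is almost inextensional when it satisfies a Bohr--Sommerfeld condition. For a typical amplitude, the best wave number of size $n$ misses this condition by about $1/n$. That wave becomes unstable at the strain $n^{-6}+h^2n^2$, whose minimum over $n$ has order $h^{3/2}$. For a residual set of amplitudes the resonances are much closer, and the critical strain falls to $h^{2-o(1)}$ along a sequence of thicknesses.

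The second theorem concerns an arbitrary smooth profile $g(\theta,z)\not\equiv0$, supported away from the ends, with amplitude $\delta\le h^\gamma$ for some $\gamma>0$. Formula (\ref{classical}) remains exact when $\delta\ll\sqrt h$, whereas
\[
c\,h^2\delta^{-2}\le\lc\le C\,h^{4/3}\delta^{-2/3}\qquad\text{for }\delta\ge\sqrt h.
\]
Hence every such imperfection causes scaling instability. For inward dents with $\delta\le h^{4/9}$, the lower bound is sharp up to a logarithmic factor. We do not determine the exact exponent for deeper non-axisymmetric dents, and we do not treat such dents when $\delta$ is fixed. As in \cite{gh}, the critical strain marks the end of the stable, linearly elastic response. We make no claim about the load carried after buckling.

Several ingredients are known. The equation for infinitesimal bendings of a surface of revolution, and the idea of tuning a concave zone to obtain a solution, go back to Cohn-Vossen \cite{cv}. The exponent $4/3$ for negatively curved shells and the corresponding oscillating ansatz appear in the formal theory of Tovstik and Smirnov \cite{ts} and in the Korn inequalities of \cite{h17}. We also use the constitutive linearization of \cite{gt,gh16}, the rotation fields of \cite{fjm,lm}, and the Korn interpolation inequality of \cite{gh14,h18}. Unlike the trivial branch in \cite{gh,hr}, ours is not explicit, and we construct it with estimates that are uniform in $h$.

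Section~\ref{sec:setup} formulates the problem and collects the general tools. Section~\ref{sec:ring} proves the $3/2$ law (Theorem~\ref{th:ring}). Section~\ref{sec:gen} treats imperfections without symmetry (Theorem~\ref{th:gen}).

\section{Axially compressed imperfect shell}\label{sec:setup}

\subsection{Boundary conditions and trivial states}
Let $g(\theta,z)$ be smooth, $2\pi$-periodic in $\theta$, and even and $2L$-periodic in $z$. Suppose that $\rho=1+\delta g>0$. The middle surface is $\bX=\rho\be_r+z\be_z$, its outward unit normal is $\bN$, and the stress-free shell is
\[
\Omega_h=\{\bX(\theta,z)+t\bN(\theta,z):\ \theta\in\mathbb T,\ 0<z<L,\ |t|<h/2\}.
\]
Its end faces are flat, because $\rho_{,z}=0$ at $z=0,L$. The energy of a deformation $\by$ is
\[
\CE(\by)=\int W(\nabla\by)+\tfrac12k(z)(\by\cdot\be_\theta)^2.
\]
The density $W$ is smooth near $I$, frame indifferent and isotropic, and $W_F(I)=0$. The tensor $\Lo=W_{FF}(I)$ is positive definite on symmetric matrices, with Young's modulus $E$ and Poisson's ratio $\nu$. The shell is compressed by prescribing
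\[
\by\cdot\be_z=0\ \text{ at }z=0,\qquad \by\cdot\be_z=(1-\lambda)L\ \text{ at }z=L.
\]
Circumferential motion is restrained in one of two ways.
\begin{itemize}
\item[(R)] \emph{Rigid restraint}, as in \cite{gh}: $k=0$, and $\by\cdot\be_\theta=0$ at $z=0,L$.
\item[(G)] \emph{Elastic grips}: $k\ge0$ is a fixed smooth, even, $2L$-periodic function, $k\not\equiv0$. It vanishes on an open interval $J_0\Subset(0,L)$, and the restriction of $g$ to $\mathbb T\times[0,L]$ has compact support in $\mathbb T\times J_0$.
\end{itemize}
We use (R) for axisymmetric shells and (G) for general ones. Without symmetry one expects (R) to produce unbounded gradients at the edges.

Let $V_h$ be the space of $H^1$ variations satisfying the homogeneous boundary conditions. Reflection in the end planes extends $\bphi\in V_h$ to a $2L$-periodic $H^1$ field with even horizontal components and odd vertical component. We call such fields \emph{symmetric}. By isotropy, the reflection preserves the energy. From now on all volume integrals are taken over one period and are \emph{divided by $h$}, and $\|\cdot\|$ is the resulting $L^2$ norm. For functions of $(\theta,z)$, or of $z$ alone, it is uniformly equivalent to the usual one. We write $a\lesssim b$ for $a\le Cb$ with $C$ independent of $h$, $\lambda$ and the wave numbers. The thickness $h$ is always assumed small.

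The trivial branches in \cite{gt,gh} satisfy $\nabla\by=I+O(\lambda)$ uniformly in $h$. An imperfect shell need not have a sharp bifurcation, so we make this property part of the definition.

\begin{definition}\label{def:crit}
Fix a large constant $M$. A \textbf{trivial state} at strain $\lambda$ is a Lipschitz critical point $\by$ of $\CE$, subject to the boundary conditions, with $\|\nabla\by-I\|_\infty\le M\lambda$. It is \textbf{stable} if $\delta^2\CE(\by;\bphi)\ge0$ for all $\bphi\in V_h$. The \textbf{critical strain} is
\[
\lc=\inf\{\lambda>0:\text{ there is no stable trivial state at strain }\lambda\}.
\]
\end{definition}
Our theorems hold for every sufficiently large $M$. Each upper bound is proved by showing that \emph{all} trivial states at the given strain are unstable.

\subsection{Stability of trivial states}
Let $e(\bphi)$ be the symmetric part of $\nabla\bphi$, and put
\[
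\St(\bphi)=\int\Lo e(\bphi):e(\bphi)+k(\bphi\cdot\be_\theta)^2 .
\]
The second Piola--Kirchhoff stress of $\by$ is $S=(\nabla\by)^{-1}W_F(\nabla\by)$, and that of $\by_0$ is denoted by $S_0$.

\begin{lemma}\label{lem:lin}
Let $\by$ and $\by_0$ satisfy the boundary conditions, with $\nabla\by-I$ and $\nabla\by_0-I$ of order $\lambda$ in $L^\infty$. Then
\begin{equation}\label{secvar}
\delta^2\CE(\by;\bphi)=\St(\bphi)+\int S:\nabla\bphi^T\nabla\bphi
+O\big(\lambda\|e(\bphi)\|\|\nabla\bphi\|+\lambda^2\|\nabla\bphi\|^2\big).
\end{equation}
If $\by$ is a critical point and the first variation at $\by_0$ satisfies $|\CE'(\by_0)\bphi|\lesssim\lambda^2\|\nabla\bphi\|$ on $V_h$, then
\begin{equation}\label{compare}
\|S-S_0\|\lesssim\lambda^{3/2}.
\end{equation}
\end{lemma}
\begin{proof}
Formula (\ref{secvar}) is the linearization of \cite{gt,gh16}. To obtain it, write $W(F)=\hat W(F^TF)$ and insert $F=I+O(\lambda)$ in
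\[
W_{FF}(F)\xi:\xi=4\hat W_{CC}(F^T\xi)_{\rm sym}:(F^T\xi)_{\rm sym}+S:\xi^T\xi .
\]
For $\bv=\by-\by_0$ we have $W_F(\nabla\by)-W_F(\nabla\by_0)=\Lo e(\bv)+O(\lambda|\nabla\bv|)$. Testing both first variations with $\bv$ gives $\St(\bv)\lesssim\lambda\|\nabla\bv\|^2+\lambda^2\|\nabla\bv\|\lesssim\lambda^3$. Finally, $S-S_0=\Lo e(\bv)+O(\lambda^2)$.
\end{proof}

To construct trivial states we use elliptic regularity at the scale $h$. A \emph{cell} is the part of the shell over a square of side comparable to $h$ in the $(\theta,z)$-plane. Put $|R|_h=\|R\|_\infty+h^{1/2}[R]_{C^{0,1/2}}$. Suppose that $|\mathsf L-\Lo|_h$ is small and that
\begin{equation}\label{linear}
\int\mathsf L\nabla\bv:\nabla\bphi+k(\bv\cdot\be_\theta)(\bphi\cdot\be_\theta)=\int R:\nabla\bphi
\quad\text{for all periodic }\bphi.
\end{equation}
After magnification by $1/h$, this is a traction problem of linear elasticity with uniformly smooth boundary. The local Schauder estimates \cite{adn} give
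\begin{equation}\label{schauder}
|\nabla\bv|_h\lesssim|R|_h+\sup_{\text{cells }Q}\Big(\operatorname*{mean}_Q\big(|\nabla\bv|^2+h^2|\bv|^2\big)\Big)^{1/2}.
\end{equation}
The term $h^2|\bv|^2$ is absent when $k=0$. If the data are invariant under reflection, it suffices to solve (\ref{linear}) among symmetric fields.

\subsection{Reduction to the middle surface}
The indices $i,j,l$ in this subsection take the values $\theta,z$. For a vector field $\bu(\theta,z)$ put $u_i=\bu\cdot\bX_{,i}$ and $w=\bu\cdot\bN$. Its membrane strain is
\begin{equation}\label{membrane}
\ve_{ij}(\bu)=\tfrac12(\bu_{,i}\cdot\bX_{,j}+\bu_{,j}\cdot\bX_{,i})
=\tfrac12(u_{i,j}+u_{j,i})-\Gamma^l_{ij}u_l-b_{ij}w,
\end{equation}
where $b_{ij}=\bX_{,ij}\cdot\bN$ and $\Gamma^l_{ij}$ are the Christoffel symbols.

\begin{lemma}[cf.\ \cite{fjm,lm,gh14,h18}]\label{lem:mid}
Let $\bphi$ be a periodic $H^1$ field and let $\bu$ be its mean in $t$. There is a skew-symmetric matrix field $A(\theta,z)$ such that
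\begin{equation}\label{rot}
\|\nabla\bphi-A\|+h\|\nabla A\|+\|\bu_{,i}-A\bX_{,i}\|+\|\ve(\bu)\|\lesssim\|e(\bphi)\|.
\end{equation}
Moreover,
\begin{equation}\label{interp}
\|\nabla\bphi\|^2\lesssim h^{-1}\|\bu\|\|e(\bphi)\|+\|\bu\|^2+\|e(\bphi)\|^2.
\end{equation}
\end{lemma}
\begin{proof}
Cover the shell by a regular grid of overlapping cells. On each cell, Korn's inequality approximates $\nabla\bphi$ by a constant skew matrix, with a uniform constant. The matrices of overlapping cells differ by at most a constant times the root mean square of $e(\bphi)$ on these cells. Joining them by a partition of unity gives $A$ and the first two bounds. Averaging $\bphi_{,i}=\nabla\bphi(\bX_{,i}+t\bN_{,i})$ in $t$ gives the third. The fourth follows because $A$ is skew.

A skew matrix is determined by its action on the tangent plane. Hence, integrating by parts on the torus,
\[
\|A\|^2\lesssim\sum_i\Big|\iint A\bX_{,i}\cdot\bu_{,i}\,d\theta dz\Big|+\|A\|\|e(\bphi)\|
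\lesssim\|\bu\|(\|\nabla A\|+\|A\|)+\|A\|\|e(\bphi)\|.
\]
This implies (\ref{interp}).
\end{proof}

Conversely, a smooth $\bu$ has the \emph{Kirchhoff--Love extension} $\bphi=\bu-t\bd$, where $\bd$ is the tangent field with $\bd\cdot\bX_{,i}=\bN\cdot\bu_{,i}$. Define the matrix $G$ by $G\bX_{,i}=\bu_{,i}$ and $G\bN=-\bd$. Its symmetric part is the tangential tensor with covariant components $\ve_{ij}(\bu)$. Therefore,
\begin{equation}\label{KL}
|\nabla\bphi-G|+|e(\bphi)-\ve(\bu)|\lesssim h(|\nabla\bu|+|\nabla^2\bu|).
\end{equation}

\section{The $3/2$ law for ring dents}\label{sec:ring}
In this section $g=g(z)$ and the boundary conditions are (R). We assume that the profile is nondegenerate in the following sense.
\begin{itemize}
\item[(D)] The closure $\Sigma$ of $\{z\in[0,L]:g''(z)>0\}$ is a nonempty subset of $(0,L)$, and $g'''\ne0$ at the zeros of $g''$ in $\Sigma$.
\end{itemize}
One example is the localized dent $g=-\exp(-1/(1-x^2))$, $x=(z-z_0)/\ell$, extended by zero for $|x|\ge1$, with $[z_0-\ell,z_0+\ell]\subset(0,L)$. Another is the corrugation $g=\cos(2\pi jz/L)$. Let $\Delta$ be the interval of all $\delta>0$ for which $\rho>0$.

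\begin{theorem}\label{th:ring}
Assume (R) and (D). Let $\delta\in\Delta$ be fixed and let $h\to0$.
\begin{itemize}
\item[(i)] For almost every $\delta$ and every $\eta>1$ there are $c,C>0$ such that
\[
c\,h^{3/2}|\log h|^{-\eta/2}\le\lc\le C\,h^{3/2}|\log h|^{\eta/2}.
\]
\item[(ii)] For every $\delta$ there are $c,C>0$ such that $ch^2\le\lc\le Ch^{4/3}$.
\item[(iii)] For all $\delta$ in a residual subset of $\Delta$, $\ \liminf_{h\to0}\lc/(h\log h)^2<\infty$.
\end{itemize}
\end{theorem}
The proof produces an axisymmetric branch of trivial states for $0\le\lambda\le ch^{5/4}$, and the lower bounds are proved on this branch. So the theorem also holds if $\lc$ is defined as in \cite{gh}, by the first loss of stability along the branch.

Unless a bound is asserted only for almost every $\delta$, its constants are uniform for $\delta$ in compact subintervals of $\Delta$. The central object is the operator
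\[
\CH_n=-\frac{d^2}{dz^2}-\omega^2q(z),\qquad q=\frac{\rho''}{\rho},\qquad\omega^2=n^2-1,
\]
with Dirichlet conditions on $(0,L)$. Norms of functions of $z$ in this section are those of $L^2(0,L)$.

\subsection{Exclusion of resonances}
\begin{lemma}\label{lem:osc}
There is an open set $O$, with $\Sigma\subset O\Subset(0,L)$, such that for $n\ge2$ and real $f\in H^2\cap H^1_0$,
\begin{align}
\omega^2\int_Of^2dz&\lesssim\|f'\|(\|f'\|+\|\CH_nf\|),\label{osc1}\\
\|f\|^2&\lesssim\omega^{-2}\|f'\|^2+\|\CH_nf\|^2.\label{osc2}
\end{align}
\end{lemma}
\begin{proof}
By (D), $q^2+q'^2\ge c>0$ on a neighborhood $O$ of $\Sigma$. Let $\chi\in C_c^\infty(0,L)$ equal 1 on $O$. Put $m=\chi^2q'$, and let $D$ be the right-hand side of (\ref{osc1}). Multiplying $\CH_nf$ by $2mf'$, or by $\psi f$ with a fixed smooth $\psi$, and integrating by parts, we get
\[
\omega^2\int(\chi^2q'^2+m'q)f^2dz=O(D),\qquad\omega^2\int\psi qf^2dz=O(D).
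\]
The choices $\psi=m'$ and $\psi=\chi^2q$ give (\ref{osc1}).

Let $\zeta$ be smooth, equal to 0 near $\Sigma$ and to 1 outside $O$. Since $q\zeta^2\le0$,
\[
\|(\zeta f)'\|^2\le\int\zeta^2f\,\CH_nf\,dz+\int\zeta'^2f^2dz.
\]
The Poincar\'e inequality and (\ref{osc1}) now give (\ref{osc2}).
\end{proof}

\begin{lemma}\label{lem:gap}
Let $\eta>1$. For almost every $\delta$ we have $\dist(0,\operatorname{spec}\CH_n)\ge(\log n)^{-\eta}$ for all large $n$.
\end{lemma}
\begin{proof}
Restrict $\delta$ to a compact interval. The eigenvalues $\mu_j(\delta)$ of $\CH_n$ are simple, hence smooth. Let $f$ be a normalized eigenfunction. By (\ref{osc2}) there is $c_0>0$ such that $|\mu_j|\le c_0$ implies $\|f'\|\ge cn$. Since $\partial_\delta q=q/(\delta\rho)$, in this case we have, for large $n$,
\begin{multline*}
\delta\frac{d\mu_j}{d\delta}=-\omega^2\int\frac{qf^2}{\rho}dz=\int\frac{(f''+\mu_jf)f}{\rho}dz\\
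=-\int\frac{f'^2}{\rho}dz+O(\|f'\|+1)\le-cn^2.
\end{multline*}
Thus $\mu_j$ passes through $[-c_0,c_0]$ at most once, and the set where $|\mu_j|<(\log n)^{-\eta}$ has measure $O(n^{-2}(\log n)^{-\eta})$. Only $O(n)$ indices $j$ contribute, because $\mu_j\ge(\pi j/L)^2-Cn^2$. The series $\sum n^{-1}(\log n)^{-\eta}$ converges, so the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Korn inequalities}
A field on the middle surface with wave number $n$ can be written as
\begin{equation}\label{mode}
\bu=(U\be_r-iV\be_\theta+Z\be_z)e^{in\theta},\qquad Y=\rho'U+Z,
\end{equation}
where $U,V,Z$ depend on $z$. Up to factors whose moduli are bounded above and below, $\ve_{\theta\theta}$, $\ve_{zz}$ and $\ve_{\theta z}$ are
\begin{equation}\label{strains}
\ve_1=U+nV,\qquad\ve_2=Y'-\rho''U,\qquad\ve_3=\rho V'-\rho'V-nY.
\end{equation}
Eliminating $U$ and $Y$ gives
\begin{equation}\label{bend}
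-\rho\,\CH_nV=\ve_3'+n\ve_2+n\rho''\ve_1.
\end{equation}

\begin{lemma}\label{lem:korn}
Let $\bphi\in V_h$. For every $\delta$ we have $\|\nabla\bphi\|^2\lesssim h^{-2}\|e(\bphi)\|^2$, and $h^{-2}$ can be replaced by $h^{-1}$ if $\bphi$ is axisymmetric. For $\eta>1$ and almost every $\delta$,
\begin{equation}\label{korn}
\|\nabla\bphi\|^2\lesssim h^{-3/2}|\log h|^{\eta/2}\|e(\bphi)\|^2.
\end{equation}
\end{lemma}
\begin{proof}
By (\ref{interp}) it suffices to estimate $\|\bu\|$. Different Fourier modes in $\theta$ are orthogonal in all the norms involved. We may therefore assume that $\bphi$ has a single wave number $n$, and by conjugation that $n\ge0$. Write $s=\|e(\bphi)\|$. Then $\|\ve_j\|\lesssim s$ by (\ref{rot}), and $V=Y=0$ at $z=0,L$.

For bounded $n$, substitute $U=\ve_1-nV$ in (\ref{strains}) and apply Gronwall's inequality to $(V,Y)$. This gives $\|\bu\|\lesssim s$ and proves the axisymmetric bound.

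For large $n$ we have $n\|\bu\|\lesssim\|\bu_{,\theta}\|\lesssim\|\nabla\bphi\|$, so (\ref{interp}) yields
\begin{equation}\label{high}
\|\bu\|\lesssim\Big(\frac1{hn^2}+\frac1n\Big)s.
\end{equation}
This proves the bound with $h^{-2}$.

Now let $\delta$ be as in Lemma~\ref{lem:gap}. By (\ref{bend}), $\CH_nV=-(\ve_3/\rho)'+F$ with $\|F\|\lesssim ns$. Let $V_1\in H^1_0$ solve $-V_1''+n^2V_1=-(\ve_3/\rho)'$. The energy estimate gives $n\|V_1\|\lesssim s$. Therefore
\[
\CH_n(V-V_1)=F+(n^2+\omega^2q)V_1
\]
has norm $O(ns)$, and $\|V\|\lesssim n(\log n)^\eta s$. The first two relations in (\ref{strains}) then give
\begin{equation}\label{low}
\|\bu\|\lesssim n^2(\log n)^\eta s.
\end{equation}
Use (\ref{low}) for $n\le h^{-1/4}|\log h|^{-\eta/4}$ and (\ref{high}) for larger $n$. In both cases $\|\bu\|\lesssim h^{-1/2}|\log h|^{\eta/2}s$, which proves (\ref{korn}).
\end{proof}

\subsection{The trivial branch}
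Let $J$ be the volume element of the coordinates $(\theta,z,t)$. For a constant $P>0$ define
\[
\bsig_t=-\frac PJ\big(\bX_{,z}\otimes(\bX_{,z}+t\bN_{,z})+q\,\bX_{,\theta}\otimes(\bX_{,\theta}+t\bN_{,\theta})\big).
\]
Its value $\bsig$ at $t=0$ is the membrane stress. For periodic $\bphi$ and skew $A(\theta,z)$,
\begin{equation}\label{equil}
\int\bsig_t:\nabla\bphi=0,\qquad\int\bsig_t:A=0.
\end{equation}
The first identity follows by integration by parts, since $\bX_{,zz}+q\bX_{,\theta\theta}=0$. The second holds because $t$ has mean zero.

Let $\bu_0=U_0(z)\be_r+Z_0(z)\be_z$, with $Z_0(0)=0$, have the tangential strain of $\Lo^{-1}\bsig$. It is determined by $\ve_{\theta\theta}=\rho U_0$ and $\ve_{zz}=\rho'U_0'+Z_0'$. The functions $U_0$ and $Z_0'$ are even and periodic. At $t=0$ we have
\[
0<\int_0^L\bsig:\Lo^{-1}\bsig\,J\,dz=-P\int_0^L(\rho'U_0'+Z_0'+\rho''U_0)\,dz=-PZ_0(L).
\]
Since $Z_0$ is proportional to $P$, we can fix $P>0$ so that $Z_0(L)=-L$.

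\begin{lemma}\label{lem:branch}
For $0\le\lambda\le ch^{5/4}$ there is an axisymmetric trivial state $\by_0$, depending continuously on $\lambda$, with
\begin{equation}\label{stress}
\|S_0-\lambda\bsig\|_\infty\lesssim\lambda(h^{1/4}+\lambda h^{-5/4}).
\end{equation}
\end{lemma}
\begin{proof}
Put $\bv_0=\bu_0+t\bd_0$, where $\bd_0\cdot\bX_{,i}=-\bN\cdot\bu_{0,i}$ and $\bd_0\cdot\bN=\bN\cdot(\Lo^{-1}\bsig)\bN$. Then $\bx+\lambda\bv_0$ satisfies the boundary conditions. The field $R_0=\Lo e(\bv_0)-\bsig_t$ is smooth, independent of $h$, and zero at $t=0$. Hence $|R_0|_h\lesssim h$. By (\ref{equil}) and (\ref{rot}),
\begin{equation}\label{resid}
\int\Lo e(\bv_0):\nabla\bphi=\int R_0:\nabla\bphi=\int R_0:(\nabla\bphi-A)=O(h\|e(\bphi)\|).
\end{equation}

Consider symmetric, axisymmetric fields with no $\be_\theta$ component. For $R$ with the corresponding invariances, let $\bv=TR$ solve (\ref{linear}) in this class, with $\mathsf L=\Lo$. Averaging over the rotations and reflections shows that (\ref{linear}) then holds for all periodic $\bphi$. Let $A$ be the rotation field of $\bv$. By axisymmetry, (\ref{rot}) and Lemma~\ref{lem:korn}, every cell satisfies
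\begin{align*}
\operatorname*{mean}_Q|\nabla\bv|^2&\lesssim h^{-1}\|\nabla\bv-A\|^2+\sup_z\int_{\mathbb T}|A|^2d\theta\\
&\lesssim h^{-1}\|e(\bv)\|^2+\|A\|^2+\|A\|\|\nabla A\|\lesssim h^{-3/2}\|e(\bv)\|^2.
\end{align*}
Testing the equation with $\bv$ gives $\|e(\bv)\|\lesssim h^{-1/2}\|R\|$. For $R=R_0$ it gives $\|e(\bv)\|\lesssim h$, by (\ref{resid}). Thus (\ref{schauder}) yields
\[
|\nabla TR|_h\lesssim h^{-5/4}|R|_h,\qquad|\nabla TR_0|_h\lesssim h^{1/4}.
\]
Let $\CQ(H)=W_F(I+H)-\Lo H$. The deformation $\by_0=\bx+\lambda\bv_0+\bv$ is a critical point if
\[
\bv=-T\big(\lambda R_0+\CQ(\lambda\nabla\bv_0+\nabla\bv)\big).
\]
On the ball $|\nabla\bv|_h\le\lambda$, the term $\CQ$ has norm $O(\lambda^2)$ and Lipschitz constant $O(\lambda)$. For $\lambda\le ch^{5/4}$ the right-hand side is therefore a contraction of this ball. Its fixed point satisfies $|\nabla\bv|_h\lesssim\lambda h^{1/4}+\lambda^2h^{-5/4}$, which gives (\ref{stress}).
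\end{proof}

By (\ref{secvar}), $\delta^2\CE(\by_0;\bphi)\ge c\|e(\bphi)\|^2-C\lambda\|\nabla\bphi\|^2$. Lemmas~\ref{lem:korn} and \ref{lem:branch} therefore prove both lower bounds in Theorem~\ref{th:ring}.

\subsection{Buckling modes}\label{sub:modes}
We first convert approximate solutions of $\CH_nV=0$ into unstable variations.

\begin{lemma}\label{lem:unst}
Let $n$ be large. Suppose that a real function $V\in C_c^\infty(O)$ satisfies
\[
\|V\|=1,\qquad\|V^{(j)}\|\lesssim n^j\quad(j\le4),\qquad\|\CH_nV\|\le\mu\lesssim n.
\]
If $\Lambda=\mu^2n^{-6}+h^2n^2\lesssim h^{4/3}$, then every trivial state at strain $C\Lambda$ is unstable, for a large constant $C$.
\end{lemma}
\begin{proof}
Define $\bu$ as the real part of (\ref{mode}), with $U=-nV$ and $Y=(\rho V'-\rho'V)/n$. Let $\bphi\in V_h$ be its Kirchhoff--Love extension. Then $\ve_1=\ve_3=0$, and $\ve_2=-\rho\CH_nV/n$ by (\ref{bend}). Since $n\lesssim h^{-1/3}$, (\ref{KL}) gives
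\[
\|e(\bphi)\|\lesssim\mu/n+hn^3,\qquad\|\nabla\bphi\|\lesssim n^2,\qquad\|\nabla\bphi\|_\infty\lesssim n^{5/2}.
\]
Using $Z=n\rho'V+Y$, we compute
\begin{align*}
-\int\bsig:\nabla\bphi^T\nabla\bphi&=P\iint\big(|\bu_{,z}|^2+q|\bu_{,\theta}|^2\big)d\theta dz+O(hn^5)\\
&=2\pi Pn^2\int_0^L(1+\rho'^2)(V'^2+\omega^2qV^2)\,dz+O(n^3)\\
&=4\pi Pn^2\int_0^L(1+\rho'^2)V'^2dz+O(n^3).
\end{align*}
In the last step we substituted $\omega^2qV=-V''-\CH_nV$ and integrated by parts. Inequality (\ref{osc1}) gives $\|V'\|\ge cn$, so this quantity is at least $cn^4$.

Let $\by$ be any trivial state with $\lambda\lesssim h^{4/3}$. By (\ref{stress}) and (\ref{compare}),
\[
\int|S-\lambda\bsig||\nabla\bphi|^2\lesssim\lambda h^{1/12}n^4+\lambda^{3/2}n^{9/2}=o(\lambda n^4).
\]
Hence (\ref{secvar}) gives $\delta^2\CE(\by;\bphi)\le n^4(C'\Lambda-c\lambda)$.
\end{proof}

Let $(z_-,z_+)$ be a component of $\{g''>0\}$ in $(0,L)$, and put
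\[
\alpha(\delta)=\frac1\pi\int_{z_-}^{z_+}\sqrt q\,dz.
\]
Then $\alpha'(\delta)>0$, since $\partial_\delta q=q/(\delta\rho)$. By (D), $q$ is negative just outside $[z_-,z_+]$. Choose a cutoff $0\le\psi\le1$, equal to 1 near $[z_-,z_+]$, such that $\tilde q=\psi q-(1-\psi)$ is negative on $\mathbb R\setminus[z_-,z_+]$.

We use the Bohr--Sommerfeld rule for a single well with simple turning points \cite[Theorem~4.1]{yaf}. In our notation it reads as follows. The function $\Phi(\xi)=\int(\tilde q+\xi)_+^{1/2}dz$ has a positive continuous derivative near 0. For large $\omega$ and every integer $j$ with $\pi(j+\frac12)/\omega$ close to $\Phi(0)$, the operator $-d^2/dz^2-\omega^2\tilde q$ on $\mathbb R$ has an eigenvalue $\tilde\mu$ with
\[
\Phi(\tilde\mu/\omega^2)=\pi(j+\tfrac12)/\omega+O(\omega^{-2}).
\]
Since $\Phi(0)=\pi\alpha$ and $\omega=n+O(1/n)$, there is an eigenvalue with
\begin{equation}\label{BS}
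|\tilde\mu|\lesssim1+n\dist(n\alpha-\tfrac12,\mathbb Z).
\end{equation}
Let $f$ be its normalized eigenfunction. The equation gives $\|f^{(j)}\|\lesssim n^j$, and
\begin{equation}\label{decay}
(f^2)''\ge c\,\omega^2f^2\quad\text{wherever }\tilde q\le-c.
\end{equation}
Hence $f$ and its derivatives are $O(e^{-cn})$ in $L^2$ outside any fixed neighborhood of $[z_-,z_+]$. Multiply $f$ by a cutoff that equals 1 near $[z_-,z_+]$ and is supported in $O\cap\{\psi=1\}$. After normalization we obtain a function $V$ as in Lemma~\ref{lem:unst}, with $\mu\lesssim|\tilde\mu|+e^{-cn}$.

\begin{proof}[Proof of the upper bounds in Theorem~\ref{th:ring}]
Part (i). The map $\delta\mapsto\alpha$ is a diffeomorphism onto its image. By the Borel--Cantelli lemma, for almost every $\delta$,
\[
\dist(m\alpha,\mathbb Z)\ge\frac{c}{m(\log2m)^\eta}\qquad\text{for all }m\ge1.
\]
Given a large integer $n_0$, Dirichlet's theorem provides coprime $l,m$ with $1\le m\le n_0$ and $|m\alpha-l|\le1/n_0$. It follows that $m\ge cn_0(\log n_0)^{-\eta}$. For $0\le j<m$, the number $(n_0+j)\alpha$ is within $1/n_0$ of $n_0\alpha+jl/m$. Modulo 1, the latter numbers are equally spaced. Thus some $n\in[n_0,2n_0]$ has $\dist(n\alpha-\frac12,\mathbb Z)\le2/m$, and (\ref{BS}) gives $\mu\lesssim(\log n_0)^\eta$. With $n_0=\lceil h^{-1/4}|\log h|^{\eta/4}\rceil$, Lemma~\ref{lem:unst} gives $\lc\lesssim h^{3/2}|\log h|^{\eta/2}$. Taking a sequence $\eta\downarrow1$ makes the exceptional set independent of $\eta$.

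Part (ii). We always have $\mu\lesssim n$. Take $n=\lceil h^{-1/3}\rceil$.

Part (iii). We work inside a compact subinterval of $\Delta$. Call $\delta$ \emph{$n$-resonant} if 0 is an eigenvalue of the operator on $\mathbb R$. By Weyl's law, this operator has $n\alpha(\delta)+o(n)$ negative eigenvalues. Since $\alpha$ is strictly increasing, every interval contains an $n$-resonant amplitude for all large $n$. Hence the amplitudes that lie at distance less than $e^{-n}$ from an $n$-resonant one, for infinitely many $n$, form a dense countable intersection of open sets. For such $\delta$ and $n$, the function $V$ built at the resonant amplitude satisfies $\|\CH_nV\|\le e^{-cn}$. Lemma~\ref{lem:unst} with $h=e^{-cn}$ gives $\lc\lesssim h^2n^2\lesssim(h\log h)^2$.
\end{proof}

\section{Imperfections without symmetry}\label{sec:gen}
In this section $g(\theta,z)$ is a fixed smooth profile, the boundary conditions are (G), and $\delta$ depends on $h$. All constants are independent of $\delta$.

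\begin{theorem}\label{th:gen}
Assume (G). Fix $\gamma>0$, let $0<\delta\le h^\gamma$, and let $h\to0$.
\begin{itemize}
\item[(i)] For every $g$,
\[
\frac{ch^2}{h+\delta^2}\le\lc\le(1+o(1))\lambda^*(h).
\]
If $\delta=o(\sqrt h)$, then $\lc/\lambda^*(h)\to1$.
\item[(ii)] If $g\not\equiv0$, then $\lc\le Ch^{4/3}\delta^{-2/3}$.
\item[(iii)] If $g<0$ somewhere and $\delta\le h^{4/9}$, then $\lc\le Ch^2\delta^{-2}|\log h|^4$.
\end{itemize}
\end{theorem}
In particular, for $g\not\equiv0$ we have $\lc/\lambda^*\to0$ if and only if $\delta/\sqrt h\to\infty$. For an inward dent with $\delta=h^\gamma$ and $4/9\le\gamma\le1/2$, we get $\lc=h^{2-2\gamma+o(1)}$.

\subsection{Korn-type inequalities}
Put $h_\delta=h+\delta^2$.

\begin{lemma}\label{lem:korn2}
For $\bphi\in V_h$, including the case $\delta=0$,
\[
\|\bphi\|^2+\|\nabla\bphi\,\be_z\|^2\lesssim\frac{h_\delta}{h^2}\St(\bphi),\qquad
\|\nabla\bphi\|^2\lesssim\frac{\sqrt{h_\delta}}{h^2}\St(\bphi).
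\]
\end{lemma}
\begin{proof}
Let $s^2=\St(\bphi)$, and let $\bu$ and $A$ be as in Lemma~\ref{lem:mid}. Define
\[
\ve^0_{\theta\theta}=u_{\theta,\theta}+w,\qquad 2\ve^0_{\theta z}=u_{\theta,z}+u_{z,\theta},\qquad\ve^0_{zz}=u_{z,z}.
\]
By (\ref{membrane}) and (\ref{rot}), $\|\ve^0\|\lesssim s+\delta\|\bu\|$.

\textbf{Step 1} (The displacement.) Consider the part of $(u_\theta,u_z,w)$ with wave number $n$ in $\theta$. We estimate $u_z$ from $\ve^0_{zz}$, then $u_\theta$ from $\ve^0_{\theta z}$ and the grip term, and then $w$ from $\ve^0_{\theta\theta}$. For this part we obtain
\begin{equation}\label{three}
\|(u_\theta,u_z,w)\|\lesssim(1+n^2)\big(\|\ve^0\|+\|\sqrt k\,u_\theta\|\big).
\end{equation}
Use (\ref{three}) for $|n|\le n_0=ch_\delta^{-1/4}$. Estimate the remaining part by its $\theta$-derivative and (\ref{interp}). This gives
\[
\|\bu\|\lesssim n_0^2(s+\delta\|\bu\|)+n_0^{-1}\big(\|\bu\|+s+(s\|\bu\|/h)^{1/2}\big).
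\]
Here $n_0^2\delta\le c^2$ and $n_0\to\infty$. For small $c$ we conclude that $\|\bu\|\lesssim s\sqrt{h_\delta}/h$. Now (\ref{interp}) bounds $\nabla\bphi$, and $\|\bphi-\bu\|\lesssim h\|\nabla\bphi\|$ bounds $\bphi$. We also get $\|\ve^0\|\lesssim sh_\delta/h$.

\textbf{Step 2} (The axial derivative.) By (\ref{rot}), $w_{,i}$ differs by $O(s)$ in $L^2$ from $\bN\cdot A\bX_{,i}+\bN_{,i}\cdot\bu$, whose $H^1$ norm is $O(s/h)$. Split $w=w_1+w_2$, where $w_1$ contains the frequencies in $(\theta,z)$ of modulus at most $1/h$. Then $\|\nabla^2w_1\|\lesssim s/h$ and $\|\nabla w_2\|\lesssim s$. Testing the identity
\[
w_{,zz}=\ve^0_{\theta\theta,zz}+\ve^0_{zz,\theta\theta}-2\ve^0_{\theta z,\theta z}
\]
with $w_1$ gives $\|w_{1,z}\|^2\lesssim\|\ve^0\|s/h\lesssim s^2h_\delta/h^2$. Korn's inequality on the flat torus gives $\|\nabla(u_\theta,u_z)\|\lesssim\|\ve^0\|+\|w\|\lesssim s+\|\bu\|$. Hence $\|\bu_{,z}\|\lesssim s\sqrt{h_\delta}/h$. Finally, $\|\nabla\bphi\,\be_z-\bu_{,z}\|\lesssim s+\delta\|\nabla\bphi\|$ by (\ref{rot}).
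\end{proof}

\subsection{The trivial branch to all orders}
We perturb from the circular shell. Each step of the iteration loses tangential derivatives but gains a factor $\delta+\lambda$. Since $\delta\le h^\gamma$, finitely many steps suffice.

\begin{lemma}\label{lem:approx}
For $\lambda\le2\lambda^*$ there is a smooth $\by_0$, satisfying the boundary conditions and compatible with reflection, such that
\[
|\nabla\by_0-I|_h\lesssim\lambda,\qquad\|S_0+\lambda E\,\be_z\otimes\be_z\|_\infty\lesssim\lambda(\delta+\lambda),
\]
and $\CE'(\by_0)\bphi=\int R_*:\nabla\bphi$ with $|R_*|_h\lesssim\lambda h^{10}$.
\end{lemma}
\begin{proof}
\textbf{Step 1} (A uniform estimate on the circular shell.) Let $[R]_m$ be the largest sup norm of the derivatives of order at most $m$ of the cylindrical components of $R$, taken with respect to $\partial_\theta$, $\partial_z$ and $h\partial_t$. Let $\bv=TR$ be the symmetric solution of (\ref{linear}) with $\delta=0$ and $\mathsf L=\Lo$. It exists by Lemma~\ref{lem:korn2}. We claim that for every $m$ there is $m'$ such that, uniformly in $h$,
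\begin{equation}\label{tame}
[\nabla TR]_m\le C_m[R]_{m'}.
\end{equation}

The operator $T$ preserves the wave number in $\theta$, so suppose first that $R$ has wave number $n$. Let $\bpsi=\partial_z^j\bv$. Its vertical component has mean zero in $z$. The argument for (\ref{three}), applied on each cylinder $t=\mathrm{const}$, gives
\[
\|\bpsi\|\lesssim(1+n^2)\St(\bpsi)^{1/2}.
\]
Every component of $\nabla\bpsi$ is a combination of components of $e(\bpsi)$, $\bpsi$, $\bpsi_{,\theta}$ and $\bpsi_{,z}$. Differentiate (\ref{linear}) $j$ times in $z$, test with $\bar\bpsi$, and move the tangential derivatives onto $R$. We obtain
\[
\St(\bpsi)\lesssim\Big((1+|n|)\sum_{i\le j+1}\|\partial_z^iR\|+\sum_{i<j}\|\partial_z^i\bv\|\Big)\big(\|e(\bpsi)\|+\|\bpsi\|\big).
\]
We use induction on $j$ and sum over $n$. It follows that every tangential derivative of $\bv$ and of $e(\bv)$, and hence of $\nabla\bv$, is bounded in $L^2$ by finitely many tangential derivatives of $R$. Sobolev embedding in $(\theta,z)$ then bounds their mean squares over every cell. Local elliptic regularity at the scale $h$, applied to the tangentially differentiated equations, proves (\ref{tame}).

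\textbf{Step 2} (Iteration.) Let $\Psi$ map the circular shell onto the imperfect one, preserving $(\theta,z,t)$. Then $\nabla\Psi-I=O(\delta)$ with all derivatives, and $\Psi$ is the identity where $k\ne0$. Define $\CQ$ by
\[
W_F(I+H\nabla\Psi^{-1})\operatorname{cof}\nabla\Psi=\Lo H+\CQ(\bx,H).
\]
Then $\CQ(\bx,0)=0$, and $\partial_H\CQ(\bx,0)=O(\delta)$ with all derivatives in $\bx$. The field $\bv_*=\nu r\be_r-z\be_z$ has linear stress $-E\be_z\otimes\be_z$ in the circular shell. So $\by\circ\Psi=\Psi+\lambda\bv_*+\bv$ defines a critical point if $\bv=-T\CQ(\bx,\lambda\nabla\bv_*+\nabla\bv)$. Put
\[
\bv^{(0)}=0,\qquad\CQ_j=\CQ(\bx,\lambda\nabla\bv_*+\nabla\bv^{(j)}),\qquad\bv^{(j+1)}=-T\CQ_j,\qquad\CQ_{-1}=0.
\]
By (\ref{tame}) and induction on $j$, for all $m$,
\[
[\CQ_j-\CQ_{j-1}]_m+[\nabla(\bv^{(j+1)}-\bv^{(j)})]_m\le C_{j,m}\lambda(\delta+\lambda)^{j+1}.
\]
The first variation at $\bv^{(j)}$ is $\int(\CQ_j-\CQ_{j-1}):\nabla\bphi$. It remains to take $j$ large, depending only on $\gamma$, and to transport back by $\Psi$.
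\end{proof}

By (\ref{compare}), every trivial state with $h^{10}\le\lambda\le2\lambda^*$ now satisfies
\begin{equation}\label{S1}
S=-\lambda E\,\be_z\otimes\be_z+S_1,\qquad\|S_1\|\lesssim\lambda(\delta+\sqrt\lambda).
\end{equation}

\subsection{Safe loads and the classical formula}
\begin{proof}[Proof of Theorem~\ref{th:gen}(i)]
\textbf{Step 1} (From coercivity to existence.) Suppose that
\begin{equation}\label{coerc}
\delta^2\CE(\by_0;\bphi)\ge c\,\St(\bphi)\qquad\text{on }V_h.
\end{equation}
By Lemma~\ref{lem:korn2}, this form controls $h^2\|\bphi\|_{H^1}^2$. The root mean square of a function $f$ over a cell is $O(\|f\|/h)$. So (\ref{schauder}) shows that (\ref{linear}), with $\mathsf L=W_{FF}(\nabla\by_0)$, has a symmetric solution with $|\nabla\bv|_h\lesssim h^{-3}|R|_h$.

The equation $\CE'(\by_0+\bv)=0$ has this form, with $R$ equal to $-R_*$ plus a remainder that is quadratic in $\nabla\bv$. The contraction principle solves it in the ball $|\nabla\bv|_h\le\lambda h^6$. The second variation changes by $O(h^6\|\nabla\bphi\|^2)=o(\St(\bphi))$. Thus $\by_0+\bv$ is a stable trivial state.

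\textbf{Step 2} (The general lower bound.) By (\ref{secvar}) and Lemmas~\ref{lem:korn2} and \ref{lem:approx}, for $\lambda\le2\lambda^*$,
\begin{equation}\label{sv0}
\delta^2\CE(\by_0;\bphi)=(1+o(1))\St(\bphi)-\lambda E\|\nabla\bphi\,\be_z\|^2+O(\lambda\delta\|\nabla\bphi\|^2).
\end{equation}
The last two terms are $O(\lambda h_\delta h^{-2}\St(\bphi))$. Hence (\ref{coerc}) holds for $\lambda\le ch^2/h_\delta$.

\textbf{Step 3} (The case $\delta=o(\sqrt h)$.) We use the result of \cite[Section~3]{gh}: on the circular shell,
\begin{equation}\label{GH}
\int\Lo e(\bpsi):e(\bpsi)\ge(1-o(1))\lambda^*E\|\bpsi_{,z}\|^2
\end{equation}
for all $H^1$ fields with $\psi_z=0$ at the ends and $\int_0^L\psi_\theta dz=0$. The second condition can be dropped. Indeed, subtracting the $z$-means of $\psi_r$ and $\psi_\theta$ is an orthogonal projection for the form on the left, and it does not change the right-hand side.

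Given $\bphi\in V_h$, let $\bpsi$ be the field on the circular shell with the same covariant components in the coordinates $(\theta,z,t)$. The coordinate frames and the Christoffel symbols of the two shells differ by $O(\delta)$. Hence
\begin{equation}\label{transfer}
|e(\bpsi)-e(\bphi)|\lesssim\delta(|e(\bphi)|+|\bphi|),\qquad|\nabla\bpsi-\nabla\bphi|\lesssim\delta(|\nabla\bphi|+|\bphi|).
\end{equation}
By Lemma~\ref{lem:korn2}, both $\delta^2\|\bphi\|^2$ and $h\delta\|\bphi\|_{H^1}^2$ are $o(\St(\bphi))$. So (\ref{sv0}) and (\ref{GH}) give
\[
\delta^2\CE(\by_0;\bphi)\ge(1-\lambda/\lambda^*-o(1))\St(\bphi).
\]
By Step 1, $\liminf\lc/\lambda^*\ge1$.

\textbf{Step 4} (The classical upper bound.) Let $m\in(\pi/L)\mathbb Z$ be nearest to $(12(1-\nu^2))^{1/4}h^{-1/2}$. Take the classical axisymmetric mode
\[
\psi_r=\Big(1-\nu t-\frac{\nu m^2t^2}{2(1-\nu)}\Big)\cos mz,\quad\psi_\theta=0,\quad\psi_z=\Big(mt-\frac\nu m\Big)\sin mz.
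\]
Up to $O(\sqrt h)$, its strain is the plane-stress strain with $e_{\theta\theta}=\cos mz$ and $e_{zz}=(m^2t-\nu)\cos mz$. Transfer it to the imperfect shell as in (\ref{transfer}). The grip term vanishes, $\|\nabla\bphi\|_\infty\lesssim m\lesssim\|\nabla\bphi\,\be_z\|$, and
\[
\frac{\St(\bphi)}{E\|\nabla\bphi\,\be_z\|^2}=(1+o(1))\Big(\frac1{m^2}+\frac{h^2m^2}{12(1-\nu^2)}\Big)=(1+o(1))\lambda^*.
\]
By (\ref{secvar}) and (\ref{S1}), every trivial state is unstable when $\lambda/\lambda^*\in(1,2]$ is fixed and $h$ is small.
\end{proof}

\subsection{Buckling modes}
It remains to prove parts (ii) and (iii). By part (i), we may assume that $\delta\ge\sqrt h$ and consider only $h^{10}\le\lambda\le2\lambda^*$. Then $\lambda\lesssim\delta^2$, and (\ref{S1}) gives $\|S_1\|\lesssim\lambda\delta$ for every trivial state.

We have $b_{\theta\theta}=-1+O(\delta)$ and $\Gamma^l_{ij}=O(\delta)$. Define $\beta=b_{\theta z}/b_{\theta\theta}=O(\delta)$ and $\kappa=-b_{zz}/(\delta b_{\theta\theta})=g_{,zz}+O(\delta)$. These estimates hold with all derivatives. To a function $p$ supported in $\mathbb T\times J_0$ we associate the field $\bu$ with components
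\[
u_\theta=p_{,\theta},\qquad u_z=-p_{,z}+2\beta p_{,\theta},\qquad w=\frac{p_{,\theta\theta}-\Gamma^l_{\theta\theta}u_l}{b_{\theta\theta}},
\]
and its Kirchhoff--Love extension $\bphi$. Substitution in (\ref{membrane}) gives
\begin{equation}\label{pot}
\ve_{\theta\theta}=0,\qquad\ve_{\theta z}=O(\delta|\nabla p|),\qquad\ve_{zz}=-\CP p+O(\delta|\nabla p|),
\end{equation}
where $\CP=\partial_z^2-2\beta\partial_\theta\partial_z-\delta\kappa\partial_\theta^2$. We take
\[
p=n^{-2}a\,e^{in\vartheta},\qquad n=\tau/\sqrt\delta,\qquad\tau\ge1,
\]
in two ways. Both are localized in $\theta$, so $n$ need not be an integer.

\medskip
\noindent\emph{Free wave, for part (ii).} Since $g\not\equiv0$ has compact support, $g_{,zz}\ge c>0$ on some small square. Let $a\not\equiv0$ be a fixed smooth real function supported in this square. Let $\vartheta$ solve
\[
\vartheta_{,z}=\big(\beta+\sqrt{\beta^2+\delta\kappa}\big)\vartheta_{,\theta},
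\]
with $\vartheta=\theta$ on the line $z=\mathrm{const}$ through the center of the square. Then $\vartheta-\theta=O(\sqrt\delta)$ with all derivatives. Choose $n=\delta^{1/6}h^{-1/3}$, so that $\tau=\delta^{2/3}h^{-1/3}\ge1$. The terms of order $n^2$ in $\CP(ae^{in\vartheta})$ cancel, and the others are $O(\tau)$. Also $w=\tilde ae^{in\vartheta}$, where $\tilde a-a=O(\sqrt\delta)$ with all derivatives. Therefore,
\begin{equation}\label{free}
\|\CP p\|\lesssim\tau n^{-2},\qquad\delta\int g_{,zz}|w_{,\theta}|^2\ge c\tau^2.
\end{equation}

\noindent\emph{Trapped wave, for part (iii).} Let $g(\theta_0,\cdot)$ have a negative minimum, and put $q_0=g_{,zz}(\theta_0,\cdot)$. The slope $g_{,z}(\theta_0,\cdot)$ starts at zero, takes a negative value, later takes a positive value, and returns to zero. So there is an interval $[z_1,z_2]\subset J_0$ with $q_0<0$ at both ends and $q_0>0$ somewhere inside. By the min-max principle, the problem
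\[
-f''=\tau^2q_0f,\qquad f(z_1)=f(z_2)=0,\qquad\|f\|=1,
\]
has solutions for a sequence $\tau=\tau_j$ with $cj\le\tau_j\le Cj$. Choose $\tau$ comparable to a large multiple of $|\log\delta|$. Let $V$ be $f$ times a fixed cutoff that vanishes near $z_1,z_2$ and differs from 1 only where $q_0<0$. As in (\ref{decay}), $\|V''+\tau^2q_0V\|\lesssim e^{-c\tau}\le\delta$ and $\|V\|=1+o(1)$. With a fixed real $\chi\in C_c^\infty(\mathbb R)$, $\chi\not\equiv0$, put
\[
\vartheta=\theta,\qquad a=\delta^{-1/8}\chi\big(\delta^{-1/4}(\theta-\theta_0)\big)V(z).
\]
Then $\|\partial_\theta^i\partial_z^ja\|\lesssim\delta^{-i/4}\tau^j$. We have $w=\tilde ae^{in\theta}$, where $\tilde a-a$ obeys the same bounds multiplied by $\delta^{1/4}$. On the support of $a$, $\kappa=q_0+O(\delta^{1/4})$. Hence
\[
e^{-in\theta}\CP(ae^{in\theta})=a_{,zz}+\tau^2\kappa a-2\beta(ina_{,z}+a_{,\theta z})-\delta\kappa(2ina_{,\theta}+a_{,\theta\theta})
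\]
has norm $O(\delta^{1/4}\tau^2)$. Using the equation for $V$ and the Poincar\'e inequality, we obtain
\begin{equation}\label{trapped}
\|\CP p\|\lesssim\delta^{5/4},\qquad
\delta\int g_{,zz}|w_{,\theta}|^2=\tau^2\int q_0a^2+o(1)=\|a_{,z}\|^2+o(1)\ge c.
\end{equation}

\medskip
Both waves are destabilized by the hoop stress. It is of order $\lambda\delta$, so (\ref{S1}) does not determine its sign. We recover it from the equilibrium equation.

\begin{lemma}\label{lem:hoop}
For both waves and every trivial state $\by$,
\begin{multline}\label{final}
\delta^2\CE(\by;\operatorname{Re}\bphi)+\delta^2\CE(\by;\operatorname{Im}\bphi)\\
\le C\Big(\|\CP p\|^2+\frac{\delta^2}{n^2}+h^2n^4\Big)-\lambda E\delta\int g_{,zz}|w_{,\theta}|^2+C\lambda\delta^{1/3}\tau^2.
\end{multline}
\end{lemma}
\begin{proof}
In both cases $hn^2\lesssim1$, and
\[
\|\bu\|+\|\nabla(u_\theta,u_z)\|\lesssim1,\quad\|w_{,z}\|\lesssim\tau,\quad\|w_{,\theta}\|\lesssim n,\quad\|\nabla^2\bu\|\lesssim n^2.
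\]
The same bounds hold in $L^\infty$ with an extra factor $\delta^{-1/6}$. (The factor needed is 1 for the free wave and $\delta^{-1/8}\tau^{1/2}$ for the trapped wave.) The function $m=|w_{,\theta}|^2=|in\vartheta_{,\theta}\tilde a+\tilde a_{,\theta}|^2$ does not contain the fast phase. It satisfies $\|\nabla^jm\|_{L^1}\lesssim n^2\delta^{-j/4}$ and $\|m\|\lesssim n^2\delta^{-1/6}$.

By (\ref{KL}) and (\ref{pot}), $\|e(\bphi)\|^2$ is bounded by the first term on the right of (\ref{final}). The grip term vanishes, and $\lambda^2\|\nabla\bphi\|^2\lesssim\lambda^2n^2\lesssim\lambda\delta\tau^2$. In view of (\ref{secvar}), only the stress term remains to be estimated.

By (\ref{KL}), $\nabla\bphi$ differs from $w_{,\theta}(\bN\otimes\be_\theta-\be_\theta\otimes\bN)$ by $O(\tau)$ in $L^2$. Put $\Pi=\be_\theta\otimes\be_\theta+\bN\otimes\bN$. Discarding the negative term $-\lambda E\|\nabla\bphi\,\be_z\|^2$, we get
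\begin{equation}\label{hoop1}
\int S:\operatorname{Re}\big(\nabla\bar\bphi^T\nabla\bphi\big)\le\int m\,S_1:\Pi+C\|S_1\|\delta^{-1/6}n\tau.
\end{equation}
The last term is $O(\lambda\delta^{1/3}\tau^2)$.

Let $\bpsi$ be the sum of $tm\bN$ and the Kirchhoff--Love extension of $m\bN$. By (\ref{membrane}) and (\ref{KL}),
\[
e(\bpsi)=m(\Pi+B)+O\big(h(|m|+|\nabla m|+|\nabla^2m|)\big),
\]
where $B=O(\delta)$ and $\be_z\cdot(\Pi+B)\be_z=-\delta g_{,zz}+O(\delta^2)$. Since $W_F(\nabla\by)=S+O(\lambda^2)$, the equation $\CE'(\by)\bpsi=0$ gives $\int S:e(\bpsi)=O(\lambda^2n^2\delta^{-1/4})$. Inserting (\ref{S1}), we find
\begin{multline*}
\int m\,S_1:\Pi+\lambda E\delta\int g_{,zz}m\\
=O\big(\delta\|S_1\|\|m\|+\lambda\delta^2n^2+\lambda hn^2\delta^{-1/2}+\lambda^2n^2\delta^{-1/4}\big).
\end{multline*}
The right-hand side is $O(\lambda\delta^{1/2}\tau^2)$, because $n^2=\tau^2/\delta$ and $h+\lambda\lesssim\delta^2$. Together with (\ref{hoop1}), this proves (\ref{final}).
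\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gen}(ii) and (iii)]
For the free wave, (\ref{free}) shows that the right-hand side of (\ref{final}) is at most
\[
\tau^2\Big(\frac C{n^4}+\frac{Ch^2n^2}\delta-c\lambda\Big)=\tau^2\big(2Ch^{4/3}\delta^{-2/3}-c\lambda\big).
\]
For the trapped wave, $\delta^{1/3}\tau^2\to0$, and (\ref{trapped}) gives the bound
\[
C\big(\delta^{5/2}+h^2\delta^{-2}|\log h|^4\big)-c\lambda.
\]
Here $\delta^{5/2}\le h^2\delta^{-2}$, since $\delta\le h^{4/9}$. In each case let $\lambda$ be a large constant multiple of the asserted bound. If $\lambda\le2\lambda^*$, every trivial state at strain $\lambda$ is unstable, so $\lc\le\lambda$. Otherwise $\lc\le\lambda$ by part (i).
\end{proof}

\end{document}
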